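# The Thurston norm of a Hecke eigenclass

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A cohomology class on a hyperbolic manifold may be measured by the smallest hypersurface dual to it, or by its harmonic representative. Let $M$ be a closed oriented hyperbolic manifold of dimension $n=2$ or $3$ and volume $V$. For $\phi\in H^1(M,\mathbb R)$, let $\|\phi\|_1$ and $\|\phi\|_2$ be the infima of the $L^1$ and $L^2$ norms of the smooth closed $1$-forms representing $\phi$. The second is the harmonic norm. When $n=3$ the first is essentially the Thurston norm, since Brock and Dunfield [5, §3] have shown that
$$
\pi\|\phi\|_{\rm Th}\le \|\phi\|_1\le 2\pi\|\phi\|_{\rm Th}. \tag{1.1}
$$
Bergeron, Şengün and Venkatesh [2] compared these norms in their work on torsion in homology, and their comparison was refined in [5]. If the injectivity radius is bounded below, the result is
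$$
\|\phi\|_2\ll \|\phi\|_1\le V^{\frac12}\|\phi\|_2. \tag{1.2}
$$
Up to a constant, the upper bound is attained by classes pulled back from a fixed manifold.

This leaves open where in the range (1.2) the Hecke eigenclasses of a congruence manifold lie, and how small a surface dual to such a class can be. It is conjectured in [2] that the second homology of a congruence $3$-manifold is spanned by surfaces of genus at most $V^C$. We are concerned with bounds in the other direction.

The best such bounds that we know of come from sup norms. If the harmonic representative $\omega$ satisfies $\|\omega\|_\infty\ll V^{-\kappa}\|\omega\|_2$, then $\|\phi\|_1\gg V^{\kappa}\|\phi\|_2$. Khayutin, Nelson and Steiner [14] obtained $\kappa=\frac14-\epsilon$ for newforms on Shimura curves over $\mathbb Q$. For the analogous problem with Maass forms over $\mathbb Q(i)$, Blomer, Harcos and Milićević [3] obtained $\kappa=\frac16-\epsilon$. To close the gap in (1.2) this way one would need the optimal exponent $\kappa=\frac12-\epsilon$. As for the genus, Belolipetsky [1] proved the lower bound $V^{\frac13-\epsilon}$ for incompressible surfaces in principal congruence covers. Linear lower bounds for cycles are known in some other locally symmetric geometries [8].

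In this paper we close the gap unconditionally, for closed manifolds of squarefree level. Fix a number field $F$, totally real if $n=2$ and with exactly one complex place if $n=3$. Let $B$ be a quaternion division algebra over $F$, ramified at all archimedean places but one. Let $\mathcal O\subset B$ be an Eichler order whose reduced discriminant $\mathfrak N$ is squarefree. Put $G=B^\times/F^\times$ and
$$
Y=G(F)\backslash G(\mathbb A_F)/K_\infty K,
$$
where $K$ is the image of $\widehat{\mathcal O}^\times$ and $K_\infty$ is a maximal connected compact subgroup of $G(F_\infty)$. We assume that $Y$ is a manifold, and from now on $M$ is a component of $Y$. Both $B$ and $\mathcal O$ are allowed to vary.

For a prime $\mathfrak p\nmid\mathfrak N$ of norm $p$, let $T_{\mathfrak p}$ be the unnormalized Hecke operator, of degree $p+1$. Call $\mathfrak p$ *good* if it is also principal in the narrow sense. The operators at good primes preserve $M$, commute, and are self-adjoint. The *degree* of $\phi$ is the dimension of the module that it generates under these operators. A class of degree $k$ is a sum of $k$ eigenclasses, and every class has degree at most the Betti number $b_1(M)$.

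**Theorem 1.** *Let $\phi\in H^1(M,\mathbb R)$ be a nonzero class of degree at most $k$.*

*(i). We have*
$$
V^{\frac12-\epsilon}\|\phi\|_2\ll_{F,k,\epsilon}\|\phi\|_1\le V^{\frac12}\|\phi\|_2 .
$$

*(ii). If $\phi$ is integral, then $\|\phi\|_1\gg_{F,k,\epsilon}V^{1-\epsilon}$.*

By (1.1), part (ii) has a topological consequence.

**Corollary.** *Let $n=3$, and let $S\subset M$ be a closed oriented non-separating surface whose dual class has degree at most $k$. Then $S$ has genus $\gg_{F,k,\epsilon}V^{1-\epsilon}$. In particular, if $V\to\infty$ and $M$ contains a non-separating surface of genus at most $V^{1-\epsilon}$, then $b_1(M)\to\infty$.*

*Remark 1.* The exponent in (ii) is best possible, as classes pulled back from a fixed level show. Some restriction on the degree is needed: when $n=2$ there is always a non-separating closed geodesic of length $O(\log V)$.

*Remark 2.* We do not treat cusped manifolds or levels that are not squarefree, and we have not tracked the dependence on $k$. Theorem 1 does not prove the upper bound conjectured in [2], and as far as we know the question it answers has not been recorded as a conjecture.

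We now describe the two results from which Theorem 1 follows. The first says that Hecke correspondences spread out a small set with almost no overlap. Fix $k\ge1$ and $0<\eta<\frac14$, and write $\mathcal L=\log V$. Fix a smooth $\psi\ge0$ with integral $1$, supported in $[\eta/2k,\eta/k]$. Give each prime $\mathfrak p\nmid\mathfrak N$ the weight
$$
w(\mathfrak p)=\frac{\log p}{p\,\mathcal L}\,\psi\Big(\frac{\log p}{\mathcal L}\Big).
$$
Let $\mathbb E$ denote summation over $k$-tuples $(\mathfrak p_1,\dots,\mathfrak p_k)$ of such primes, with weight $\prod w(\mathfrak p_j)$. For each tuple put
$$
T=T_{\mathfrak p_1}\cdots T_{\mathfrak p_k},\qquad q=p_1\cdots p_k\le V^\eta .
$$

**Theorem 2.** *Let $0<t\le V^{1-2\eta}$. Let $u:Y\to[0,1]$ be Lipschitz, with $|du|\le 3u$ and $\int_Y u\le t$. Then as $V\to\infty$, uniformly in $u$ and $t$,*
$$
\mathbb E\ \frac1q\int_{\{Tu\ge 3/2\}}Tu=o(t).
$$

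Think of $u$ as the indicator function of a set of volume $t$. Then $Tu$ has integral about $qt$, and the theorem says that almost every neighbour of the set is the neighbour of just one of its points.

Theorem 2 would follow easily if the normalized Hecke eigenvalues of every form on $Y$ had mean square $1$ over our primes. This is not known for primes as small as $V^\eta$. Nor would the Ramanujan bound be a substitute: for graphs, it guarantees only half of the largest possible expansion (Kahale [13]).

We therefore divide the forms according to the size of the sum of $(\lambda(\mathfrak p)^2-1)/p$, and treat the two classes by different arguments. A division according to the symmetric square near $s=1$ was used by Holowinsky and Soundararajan [10] for mass equidistribution. Here the forms with a small sum cause no overlap. Those with a large sum have a zero of the symmetric square $L$-function close to $1$, so by a theorem of Thorner and Zaman [19] they are bounded in number. They may still carry much of $u$. But overlaps occur on sets of volume about $qt$, which ranges over $\asymp\log V$ dyadic scales, and a bounded number of functions can be significant at only a few of these scales.

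The second result concerns cycles of least mass. In §4 we replace $M$ by a graph of bounded degree with $\asymp V$ edges, and represent $\phi$ by cochains on it.

**Theorem 3.** *Fix $1<r<2$ and $0<\epsilon<1$. Let $\phi\neq0$ have degree at most $k$, and let $\alpha$ be a cochain of least $\ell^1$ norm representing $\phi$. Let $N(s)$ be the number of edges with $|\alpha(e)|\ge s$, and let $\tau>0$ maximize $s^rN(s)$. If $V$ is large in terms of $F,k,r,\epsilon$, then $N(\tau)\ge V^{1-\epsilon}$.*

Hecke operators are a familiar tool for showing that eigenfunctions do not concentrate; see for example Brooks and Lindenstrauss [6]. The difficulty here is that $\alpha$ satisfies the Hecke relations only modulo coboundaries. We remove the coboundary by pairing with a flow that certifies the minimality of $\alpha$, and Theorem 2 lets us carry this flow through the Hecke correspondence.

## 2. Preliminaries on Hecke eigenvalues

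Implied constants in §§2–3 may depend on $F$, $k$, $\eta$ and $\psi$. We begin with some standard facts; see [16] for the arithmetic of $Y$.

The components of $Y$ have equal volume and are indexed by a quotient of the narrow class group. The volume formula gives $\mathrm N\mathfrak N\ll V^2$. The injectivity radius of $M$ is $\gg1$, by Kronecker's theorem applied to the eigenvalue ratios of elements of $\pi_1(M)$, which are units of bounded degree. By [9] and [12] the first positive Laplace eigenvalue of $M$ is $\gg1$. Buser's inequality [7] then bounds the Cheeger constant below, so that
$$
\int_M f\ll\int_M|df| \tag{2.1}
$$
for every Lipschitz $f\ge0$ that vanishes on at least half of $M$.

By the Jacquet–Langlands correspondence [12], $L^2(Y)$ is the orthogonal sum of the locally constant functions and of spaces $L^2_\pi$. Here $\pi$ runs over certain cuspidal representations of $GL_2(\mathbb A_F)$ with trivial central character and conductor dividing $\mathfrak N$. On $L^2_\pi$ the Laplacian acts by a scalar $\nu_\pi$, and $T_{\mathfrak p}$ acts by the real number $\sqrt p\,\lambda_\pi(\mathfrak p)$. The analytic conductor of $\pi$ is $(V(2+\nu_\pi))^{O(1)}$. By Matsushima's formula, the eigenvalues of an eigenclass in $H^1(M,\mathbb R)$ also have the form $\sqrt p\,\lambda_\pi(\mathfrak p)$, for a cuspidal $\pi$ with trivial central character, conductor dividing $\mathfrak N$, and bounded archimedean parameters.

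By the prime ideal theorem for narrow classes, $\sum w(\mathfrak p)=1+o(1)$, and the good primes have total weight $\gg1$. The primes in any range $x<p\le2x$ have total weight $\ll1/\mathcal L$. Put
$$
m(\pi)=\sum_{\mathfrak p}w(\mathfrak p)\lambda_\pi(\mathfrak p)^2 .
$$

We shall use the following case of Thorner and Zaman [19, Theorem 1.2]. Let $\Pi$ run over the cuspidal representations of $GL_3(\mathbb A_F)$ with trivial central character and analytic conductor at most $Q$. Then for $0\le\sigma\le1$,
$$
\sum_\Pi\#\{\rho:\ L(\rho,\Pi)=0,\ \operatorname{Re}\rho>\sigma,\ |\operatorname{Im}\rho|\le1\}\ll Q^{c(1-\sigma)}, \tag{2.2}
$$
where $c=81\cdot10^7$.

**Lemma 1.** *(i). If $\nu_\pi\le V^4$, or if $\pi$ belongs to an eigenclass, then $m(\pi)\ll1$.*

*(ii). Fix $0<\delta<1$. For large $V$, all but $O_\delta(1)$ of the $\pi$ with $\nu_\pi\le\delta^{-2}$ satisfy $m(\pi)\le1+\delta$.*

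*Proof.* We have $L(s,\pi\times\tilde\pi)=\zeta_F(s)L(s,\mathrm{sym}^2\pi)$, and the logarithm of the analytic conductor is $O(\mathcal L)$. As in [18], the Hadamard factorization gives, for $0<x\le1$,
$$
-\frac{L'}{L}(1+x,\pi\times\tilde\pi)+\sum_\rho\operatorname{Re}\frac1{1+x-\rho}\le\frac1x+O(\mathcal L), \tag{2.3}
$$
where $\rho$ runs over the nontrivial zeros. The first term is a Dirichlet series with nonnegative coefficients, and each term in the sum over $\rho$ is positive. Taking $x=1/\mathcal L$ gives $\sum_{p\le V}\lambda_\pi(\mathfrak p)^2(\log p)/p\ll\mathcal L$, which proves (i).

Now consider (ii). Each local component of $\pi$ at a finite place is unramified or an unramified twist of the Steinberg representation. A dihedral $\pi$ is therefore unramified at all finite places. If also $\nu_\pi\le\delta^{-2}$, its analytic conductor is bounded, so there are only $O_\delta(1)$ such $\pi$, and we discard them.

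For the others, $\Pi=\mathrm{sym}^2\pi$ is cuspidal [9]. It determines $\pi$ up to a quadratic twist [17, Theorem 4.1.2]. The twist must be unramified at all finite places because $\mathfrak N$ is squarefree. Thus each $\Pi$ arises $O(1)$ times.

Let $A\ge1$ be fixed. By (2.2) with $Q=V^{O(1)}$, for all but $O_A(1)$ of our $\pi$ the function $L(s,\Pi)$ has no zero with $|\rho-1|\le A/\mathcal L$. Write $-\frac{L'}{L}(s,\Pi)=\sum\Lambda_\Pi(\mathfrak a)\mathrm N\mathfrak a^{-s}$ and $\hat\psi(z)=\int\psi(y)e^{yz}\,dy$. The explicit formula reads
$$
\frac1{\mathcal L}\sum_{\mathfrak a}\frac{\Lambda_\Pi(\mathfrak a)}{\mathrm N\mathfrak a}\,\psi\Big(\frac{\log\mathrm N\mathfrak a}{\mathcal L}\Big)=-\sum_\rho\hat\psi\big(\mathcal L(\rho-1)\big), \tag{2.4}
$$
where now the trivial zeros are included.

For $\mathfrak p\nmid\mathfrak N$ we have $\Lambda_\Pi(\mathfrak p)=(\lambda_\pi(\mathfrak p)^2-1)\log p$. The local parameters of $\Pi$ are at most $p^{2/5}$ in size [15], so the higher prime powers and the $O(1)$ relevant primes dividing $\mathfrak N$ contribute $o(1)$. Hence the left side of (2.4) is $m(\pi)-1+o(1)$.

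The number of zeros within distance $x$ of $1$ is $\ll1+x\mathcal L$ for $x\le1$, by (2.3). It is $\ll x^2\mathcal L$ for $x\ge1$; see [11, §5.3]. Also $\hat\psi(z)\ll(1+|z|)^{-3}$ when $\operatorname{Re}z\le0$. Summing dyadically, we find that the right side of (2.4) is $O(A^{-2}+\mathcal L^{-2})$ for the $\pi$ that remain. Taking $A$ large in terms of $\delta$ proves (ii). $\square$

For $I\subset\{1,\dots,k\}$ put $T_I=\prod_{j\in I}T_{\mathfrak p_j}$ and $q_I=\prod_{j\in I}p_j$.

**Lemma 2.** *For every Lipschitz function $f$ on $Y$ and every $I$,*
$$
\mathbb E\ q_I^{-1}\|T_If\|_2^2\ll\|f\|_2^2+V^{\eta-1}\Big(\sum_{M'}\Big|\int_{M'}f\Big|\Big)^2+V^{-3}\|df\|_2^2,
$$
*where $M'$ runs over the components of $Y$.*

*Proof.* Expand $f$ spectrally. A component $f_\pi$ with $\nu_\pi\le V^4$ contributes $\ll m(\pi)^{|I|}\|f_\pi\|_2^2$, and Lemma 1(i) applies. The components with $\nu_\pi>V^4$ have total squared norm at most $V^{-4}\|df\|_2^2$. For these, and for the locally constant part, use the trivial bound $\|T_I\|\ll q_I$. $\square$

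## 3. Proof of Theorem 2

Let $D=\prod(p_j+1)=(1+o(1))q$ be the degree of $T$. For functions $f,g$ on $Y$ that may depend on the tuple of primes, write $\langle f,g\rangle_*=\mathbb E\,q^{-1}\langle f,g\rangle$, and let $\|\cdot\|_*$ be the associated norm. We have $\|u\|_2^2\le t$ and $\|du\|_2^2\le9t$. Lemma 2 gives
$$
\|Tu\|_*^2\ll t. \tag{3.1}
$$

Fix $0<\delta<1$ and $H\ge2$, and put $f=\min(Tu,H)$. Let $u'$ be the projection of $u$ to the sum of the $O_\delta(1)$ spaces $L^2_\pi$ excluded in Lemma 1(ii). We bound $\langle f,Tu\rangle_*$ by treating $u-u'$ and $u'$ separately.

**Case (i): The typical forms.** The function $u-u'$ has three parts.

- The part with $\nu_\pi\le\delta^{-2}$ has image under $T$ of squared $*$-norm at most $(1+\delta)^k\|u\|_2^2$.
- The part with $\nu_\pi>\delta^{-2}$ has squared $L^2$ norm at most $9\delta^2t$. By Lemma 2 its image has squared $*$-norm $\ll\delta^2t+o(t)$.
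- The locally constant part has image of squared $*$-norm $\ll V^{\eta-1}t^2=o(t)$.

For large $V$ it follows that
$$
\|T(u-u')\|_*\le\|u\|_2+O(\delta\sqrt t). \tag{3.2}
$$

**Case (ii): The exceptional forms.** Let $v$ be the component of $u'$ in one of the excluded spaces $L^2_\pi$. Let $v^*$ be the decreasing rearrangement of $|v|$, and put
$$
h(s)=s^{-\frac12}\int_0^sv^*(y)\,dy .
$$
Hardy's inequality gives $\int_0^\infty h(s)^2\,ds/s\le4\|v\|_2^2\le4t$. We also have $h(s')\ge h(s)/2$ for $s\le s'\le4s$. The tuples for which $Dt$ lies in a given dyadic interval have total weight $\ll1/\mathcal L$. Therefore
$$
\mathbb E\,h(Dt)^2\ll t/\mathcal L .
$$

Since $0\le f\le H$ and $\int f\le Dt$, we have $|\langle f,v\rangle|\le H\sqrt{Dt}\,h(Dt)$. Also $Tv=\sqrt q\prod_j\lambda_\pi(\mathfrak p_j)\,v$. By Cauchy–Schwarz and Lemma 1(i),
$$
|\langle f,Tv\rangle_*|\ll H\sqrt t\ m(\pi)^{k/2}\,(t/\mathcal L)^{\frac12}=o(t).
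$$
There are only $O_\delta(1)$ components $v$, so
$$
\langle f,Tu'\rangle_*=o(t). \tag{3.3}
$$

We now combine the two cases. Since $0\le f\le Tu$, (3.2) and (3.3) give
$$
\|f\|_*^2\le\langle f,Tu\rangle_*\le\|f\|_*\big(\|u\|_2+O(\delta\sqrt t)\big)+o(t).
$$
Hence
$$
\|f\|_*^2\le\|u\|_2^2+O(\delta t)+o(t). \tag{3.4}
$$

As $0\le u\le1$, we have $T(u^2)\le\min\big(Tu,(Tu)^2\big)$. Checking the ranges $Tu<\frac32$, $\frac32\le Tu\le H$ and $Tu>H$ in turn, we obtain the pointwise inequality
$$
\tfrac12\,Tu\cdot\mathbf 1_{\{Tu\ge3/2\}}\le f^2-T(u^2)+\frac{3}{2H}(Tu)^2 .
$$
Integrate this over $Y$, note that $\int T(u^2)=D\|u\|_2^2$, and average over the primes. By (3.1) and (3.4),
$$
\mathbb E\ \frac1q\int_{\{Tu\ge3/2\}}Tu\ll\delta t+\frac tH+o(t).
$$
The implied constant does not depend on $\delta$ or $H$, and Theorem 2 follows. $\square$

## 4. Proof of Theorem 3

**The graph.** Fix $r_0=r_0(F)\in(0,1)$ such that $10r_0$ is less than the injectivity radius of $M$. Take a maximal $r_0$-separated subset of $M$ as the set of vertices, and join two vertices when their distance is less than $4r_0$. Orient each edge $e$, from $e^-$ to $e^+$. The graph has bounded degree and $\asymp V$ edges. Lift it to $\mathbb H^n$.

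We say that a cochain $\alpha$ *represents* $\phi$ if its lift is $f(e^+)-f(e^-)$, for a function $f$ on the lifted vertices satisfying
$$
f(\gamma v)=f(v)+\phi(\gamma)\qquad(\gamma\in\pi_1(M)).
$$
These cochains form a coset of the space of coboundaries, so one of least $\ell^1$ norm exists.

Choose a smooth partition of unity $\chi_v$ on $M$, with $\chi_v$ supported in $B(v,2r_0)$, equal to $1$ on $B(v,r_0/4)$, and with first and second derivatives $O(1)$. If $\alpha$ represents $\phi$, then $d\big(\sum f(v)\chi_v\big)$ descends from $\mathbb H^n$ to a closed form $a$ on $M$ that represents $\phi$. Moreover
$$
|a(x)|+|\nabla a(x)|\ll\max\{|\alpha(e)|:\ e^-,e^+\in B(x,2r_0)\}. \tag{4.1}
$$

To pass back from forms to cochains, let $\kappa_v$ be a fixed smooth radial bump of integral $1$, centred at $v$ and supported in $B(v,r_0/4)$. For each edge $e$, slide $\kappa_{e^-}$ to $\kappa_{e^+}$ by the hyperbolic translations along $e$, and integrate the moving bump times its velocity field over time. This gives a smooth $1$-form $S_e$, supported in $B(e^-,5r_0)$, with
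$$
|S_e|\ll1,\qquad d^*S_e=\kappa_{e^+}-\kappa_{e^-}.
$$
If $\omega$ is a closed form representing $\phi$, then $e\mapsto\langle\omega,S_e\rangle$ is a cochain representing $\phi$. For the form $a$ above we have $\langle a,S_e\rangle=\alpha(e)$. Consequently a cochain $\alpha$ of least $\ell^1$ norm satisfies
$$
\|\alpha\|_{\ell^1}\ll\|\phi\|_1,\qquad\|\phi\|_2\ll\|\alpha\|_{\ell^2}. \tag{4.2}
$$

**The size of $a$.** Suppose that Theorem 3 fails along a sequence with $V\to\infty$. Rescale $\phi$ so that $\tau=1$, and put $t=N(1)$. Then
$$
1\le t\le V^{1-\epsilon},\qquad N(s)\le ts^{-r}\quad\text{for all }s>0. \tag{4.3}
$$
Take $\eta=\frac\epsilon4\big(\frac2r-1\big)$. We shall use three further fixed parameters: a large $H$, a large integer $R$, and a small $\delta>0$. Implied constants below depend only on $F,k,r,\epsilon$ unless indicated. The $o$-terms may also depend on $H,R,\delta$.

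By (4.3) we have $\max|\alpha|\le t^{1/r}$, and so
$$
\|\alpha\|_{\ell^2}^2=\int_0^{t^{1/r}}2sN(s)\,ds\ll t^{2/r}. \tag{4.4}
$$
By (4.1), the set where $|a|\ge s$ is covered by $O(ts^{-r})$ balls of radius $5r_0$. Write $|a|=a_s+a^s$, where $a_s=\min(|a|,s)$. Then
$$
\|a_s\|_2^2\ll ts^{2-r},\qquad\|a^s\|_1\ll ts^{1-r},\qquad\|a\|_1\ll t^{1/r}V^{1-1/r}. \tag{4.5}
$$
We have $V^{\eta-1}\|a\|_1^2\ll tV^\eta(t/V)^{2/r-1}=o(t)$. By (4.1) and (4.4) we also have $\|d a_s\|_2\ll V$. Extending $a_s$ by zero to $Y$, we deduce from Lemma 2 that for fixed $s$ and large $V$,
$$
\mathbb E\ q_I^{-1}\|T_Ia_s\|_2^2\ll ts^{2-r}. \tag{4.6}
$$

**A flow through the large edges.** Since $\alpha$ minimizes the $\ell^1$ norm in its coset, some subgradient $\xi$ of that norm at $\alpha$ is orthogonal to all coboundaries. Thus $|\xi|\le1$, $\xi(e)\alpha(e)=|\alpha(e)|$, and $\xi$ has divergence zero at every vertex. Reorient the edges so that $\xi\ge0$. Then $\alpha\ge0$, and $\xi=1$ on the set $E=\{e:\alpha(e)\ge1\}$, which has $t$ elements.

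Being a nonnegative circulation, $\xi$ can be written as $\sum c_\gamma\mathbf 1_\gamma$, with $c_\gamma>0$ and $\gamma$ running over directed simple cycles. For $e\in\gamma$, let $j_\gamma(e)$ be the number of steps along $\gamma$, in either direction, from $e$ to the nearest edge of $E$. It is infinite if $\gamma$ misses $E$. Define
$$
z(e)=\sum_{\gamma\ni e}c_\gamma\max\Big(0,\,1-\frac{j_\gamma(e)}R\Big).
$$
Then $0\le z\le1$, $z=1$ on $E$, and $z$ is supported within $R$ steps of $E$. Since $\sum c_\gamma|\gamma\cap E|=t$, we have $\sum z(e)\le Rt$. The divergence of $z$ is $O(1/R)$ at each vertex, and has $\ell^1$ norm at most $2t$. So the form $Z=\sum z(e)S_e$ satisfies
$$
\langle a,Z\rangle\ge t,\quad\|Z\|_\infty\ll1,\quad\|Z\|_1\ll Rt,\quad\|d^*Z\|_\infty\ll\frac1R,\quad\|d^*Z\|_1\ll t. \tag{4.7}
$$

Let $\Omega$ be the union of the support of $Z$ and the set where $|a|\ge\delta$. It is covered by $O_{R,\delta}(t)$ balls of radius $5r_0$. Put $u(x)=e^{-3\operatorname{dist}(x,\Omega)}$ on $M$, and $u=0$ on the rest of $Y$. Balls of radius $y$ have volume $O(e^{2y})$, so $\int u\ll_{R,\delta}t$. For large $V$, Theorem 2 applies to $u$.

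**The choice of primes.** Write $\phi=\phi_1+\dots+\phi_k$ as a sum of eigenclasses, splitting one of them into equal parts if necessary. Let $\mu_j(\mathfrak p)$ be the eigenvalue of $T_{\mathfrak p}$ on $\phi_j$. The tuples of good primes have total weight $\gg1$. By Lemma 1(i), (4.6), Theorem 2 and Markov's inequality, we may fix a tuple of good primes with $|\mu_j(\mathfrak p_j)|\ll\sqrt{p_j}$ for all $j$, and
$$
\|T_Ia_s\|_2^2\ll q_I\,ts^{2-r}\quad(\text{all }I,\ s\in\{\delta,H\}),\qquad\int_{\{Tu\ge3/2\}}Tu=o(qt). \tag{4.8}
$$

The operator $\prod_j\big(T_{\mathfrak p_j}-\mu_j(\mathfrak p_j)\big)$ annihilates $\phi$. Expanding the product, we find a smooth function $\beta$ on $M$ such that
$$
Ta=g+d\beta,\qquad g=\sum_{I\ne\{1,\dots,k\}}c_IT_Ia,\qquad|c_I|\ll\sqrt{q/q_I}. \tag{4.9}
$$
We have $|g|\le g_s+g^s$, where $g_s=\sum|c_I|T_Ia_s$ and $g^s=\sum|c_I|T_Ia^s$. For each $I$ in these sums, $q/q_I\ge V^{\eta/2k}$. So by (4.5) and (4.8), for $s\in\{\delta,H\}$,
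$$
\|g_s\|_2^2\ll qts^{2-r},\qquad\|g^s\|_1=o(qt). \tag{4.10}
$$

Let $\vartheta$ equal $1$ on $[0,\frac32]$, vanish on $[2,\infty)$, and be linear in between. We shall pair (4.9) with the Lipschitz form
$$
W=\theta\cdot TZ,\qquad\text{where }\theta=\vartheta(Tu).
$$
Locally $T=\sum_{i=1}^D\iota_i^*$, where the $\iota_i$ are local isometries of $M$ and $D$ is as in §3. In particular $T$ commutes with $d$ and $d^*$. Since $u=1$ on $\Omega$, at a point $y$ with $\theta(y)>0$ **at most one of the points $\iota_i(y)$ lies in $\Omega$**. With (4.7), this gives
$$
|W|\le\theta\,T|Z|\ll1,\qquad\big\|\theta\,T|Z|\big\|_2^2\ll qRt. \tag{4.11}
$$

**The left side of (4.9).** We have
$$
\langle Ta,W\rangle=\sum_{i,j}\int_M\theta\ \iota_i^*a\cdot\iota_j^*Z .
$$
The terms with $i=j$ give
$$
D\langle a,Z\rangle-\int_M(1-\theta)\,T(a\cdot Z).
$$
Since $|a\cdot Z|\ll Hu+a^H$, the last integral is $\ll qtH^{1-r}+o(qt)$ by (4.5) and (4.8).

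In a nonzero term with $i\ne j$ we have $\iota_j(y)\in\Omega$. Hence $\iota_i(y)\notin\Omega$, and $|a|=a_\delta$ at that point. By (4.8) and (4.11), these terms contribute at most
$$
\int_M\theta\,T|Z|\cdot Ta_\delta\ll qtR^{\frac12}\delta^{1-\frac r2}.
$$
As $D\ge q$ and $\langle a,Z\rangle\ge t$, we conclude that
$$
\langle Ta,W\rangle\ge qt\Big(1-O\big(H^{1-r}+R^{\frac12}\delta^{1-\frac r2}\big)-o(1)\Big). \tag{4.12}
$$

**The right side of (4.9).** From (4.10) with $s=\delta$ and (4.11),
$$
|\langle g,W\rangle|\ll qtR^{\frac12}\delta^{1-\frac r2}+o(qt). \tag{4.13}
$$

It remains to bound $\langle d\beta,W\rangle=\langle\beta,d^*W\rangle$. We have
$$
d^*W=\theta\,Td^*Z-d\theta\cdot TZ .
$$
The first term is $O(1/R)$ pointwise, because $d^*Z$ is supported in $\Omega$, and it has $L^1$ norm $O(qt)$. The second vanishes almost everywhere outside the set $\{\frac32<Tu<2\}$, which has volume $o(qt)$ by (4.8). On that set it is $O(1)$, because $|dTu|\le3Tu$ and $|TZ|\ll1$ there. Therefore
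$$
\|d^*W\|_\infty\ll1,\qquad\|d^*W\|_2^2\ll qt/R+o(qt). \tag{4.14}
$$

We control $\beta$ by deducing a Poincaré inequality from (2.1), in the manner of Bobkov and Houdré [4]. Add a constant so that $\beta$ has median zero, and put
$$
J=\int_M|\beta|\min(|\beta|,H).
$$
By (4.9), we have $|d\beta|\le(Ta^H+g^H)+(Ta_H+g_H)$. By (4.5), (4.8) and (4.10), for large $V$ the first bracket has $L^1$ norm $\ll qtH^{1-r}$, and the second has squared $L^2$ norm $\ll qtH^{2-r}$. Apply (2.1) to $\beta_\pm\min(\beta_\pm,H)$, where $\beta_\pm$ are the positive and negative parts of $\beta$. This gives
$$
J\ll\int_M\min(|\beta|,H)\,|d\beta|\ll qtH^{2-r}+J^{\frac12}\big(qtH^{2-r}\big)^{\frac12},
$$
so that $J\ll qtH^{2-r}$.

The integral of $|\beta|$ over $\{|\beta|>H\}$ is at most $J/H$, and the integral of $\beta^2$ over the complement is at most $J$. With (4.14) we obtain
$$
|\langle d\beta,W\rangle|\ll qt\big(H^{1-r}+H^{1-\frac r2}R^{-\frac12}\big)+o(qt). \tag{4.15}
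$$

**The contradiction.** Combining (4.9), (4.12), (4.13) and (4.15), we find that
$$
1\ll H^{1-r}+H^{1-\frac r2}R^{-\frac12}+R^{\frac12}\delta^{1-\frac r2}+o(1).
$$
The implied constant is independent of $H$, $R$ and $\delta$. Since $1<r<2$, we reach a contradiction by choosing $H$ large, then $R$ large, then $\delta$ small, and finally letting $V\to\infty$. $\square$

## 5. Proof of Theorem 1

Let $\alpha$ be a cochain of least $\ell^1$ norm representing $\phi$. Let $\tau$ be as in Theorem 3, and put $t=N(\tau)$. Theorem 3 gives $t\gg V^{1-\epsilon}$; for bounded $V$ this holds simply because $t\ge1$.

**Case (i): Real classes.** The upper bound is the Cauchy–Schwarz inequality. For the lower bound, we have $\|\alpha\|_{\ell^1}\ge\tau t$. The computation (4.4) used only the maximality of $\tau$, and it gives $\|\alpha\|_{\ell^2}\ll\tau t^{1/r}$. By (4.2),
$$
\frac{\|\phi\|_1}{\|\phi\|_2}\gg t^{1-\frac1r}\gg V^{(1-\epsilon)(1-\frac1r)}.
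$$
Taking $r$ close to $2$ and $\epsilon$ small proves Theorem 1(i).

**Case (ii): Integral classes.** Let $f$ be the function on the lifted vertices that defines $\alpha$. Since $\phi$ is integral, for each $y\in[0,1]$ the function $\lfloor f+y\rfloor$ defines an integer-valued cochain representing $\phi$. The identity
$$
\int_0^1\big|\lfloor x+y\rfloor-\lfloor x'+y\rfloor\big|\,dy=|x-x'|
$$
shows that these cochains have mean $\ell^1$ norm $\|\alpha\|_{\ell^1}$. So one of them is also of least norm, and we may assume that $\alpha$ is integer-valued. Then $\|\alpha\|_{\ell^1}\ge t$, and (4.2) gives $\|\phi\|_1\gg V^{1-\epsilon}$. $\square$
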